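# The sharp threshold for uniqueness by noise in parabolic stochastic evolution equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $dX+AX\,dt=A^\beta F(t,X)\,dt+A^{-\delta}dW$ in a Hilbert space, where $F$ is bounded and $\theta$-Hölder, and $\theta=0$ means merely measurable. We prove strong existence and pathwise uniqueness, from every initial condition, when $\beta+(1-\theta)(\frac12+\delta)<1$. When this inequality fails, including at equality, we construct drifts for which even uniqueness in law fails. The case $\beta=\delta=\theta=0$ is Veretennikov's theorem in infinite dimensions, previously known only for almost every initial condition. On the line $\beta+\delta=\frac12$ we also prove uniqueness in law for every continuous $F$.

## 1. Introduction

Let $H$ be an infinite-dimensional real separable Hilbert space with orthonormal basis $(e_i)$. Let $Ae_i=a_ie_i$ with $0<a_1\le a_2\le\dots\to\infty$, and let $W=(W^i)$ be a cylindrical Wiener process. Fix $T>0$ and $\beta,\delta\in\mathbb R$, and consider

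$$dX+AX\,dt=A^\beta F(t,X)\,dt+A^{-\delta}dW,\qquad X_0=x\in H. \tag{1}$$

Our standing assumption is that $Z_t=\int_0^te^{-(t-r)A}A^{-\delta}dW_r$ has continuous paths in $H$. This holds if $\operatorname{Tr}A^{-1-2\delta+\varepsilon}<\infty$ for some $\varepsilon>0$. It forces
$$h:=\tfrac12+\delta>0.$$

A *solution* is a continuous adapted $H$-valued process, on some filtered probability space, that satisfies (1) in each coordinate. For $\beta<1$ and the drifts below, this is the usual mild solution. A solution is *strong* if it is adapted to the augmented filtration of $W$.

For $\theta\in[0,1)$, let $\mathcal C^\theta$ be the class of Borel maps $F:[0,T]\times H\to H$ such that, for some $L>0$,

$$|F(t,x)|\le L,\qquad |F(t,x)-F(t,y)|\le L|x-y|^\theta\quad(x\ne y). \tag{2}$$

Thus $\mathcal C^0$ consists of all bounded Borel maps.

### Previous results

*Measurable drift.* In finite dimensions, bounded measurable drifts give pathwise uniqueness (Veretennikov [V]). For $\beta=\delta=0$, Da Prato and Flandoli [DF] treated Hölder drifts on $H$, and Wang [W] treated Dini drifts. Da Prato, Flandoli, Priola and Röckner [DFPR] treated bounded measurable drifts, but only for almost every $x$ with respect to a Gaussian measure. Pathwise uniqueness for every $x$ remained open even for bounded continuous drifts; see [P1, ABGS]. Bertacco, Orrieri and Scarpa [BOS] proved uniqueness *in law* for bounded measurable drifts when $\beta,\delta\ge0$ and $\beta+\delta<\frac12$.

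*Hölder drift.* For $\beta=0$, Anzeletti, Butkovsky, Gerencsér and Shaposhnikov [ABGS] proved strong well-posedness when
$$\theta>\tfrac{2\delta}{1+2\delta}\ \ (0\le\delta\le\tfrac12),\qquad \theta>\tfrac12\ \ (\tfrac12\le\delta\le\tfrac34),\qquad \theta>\sqrt{\delta-\tfrac12}\ \ (\tfrac34\le\delta<\tfrac32).$$
Addona, Bignamini, Orrieri and Scarpa [ABOS] treated $\beta+\delta\le\frac12$. Their pathwise result requires, among other conditions, that $A^{-2(1-\beta-(1-\theta)h)+\varepsilon}$ be trace class. When $\beta+\delta=\frac12$ it also requires smallness of $F$, and they ask whether this can be removed.

*The range $\beta+\delta\ge\frac12$.* For $\beta=\frac12$ and $\delta=0$, Priola [P1, P2] proved uniqueness in law for locally Hölder $F$. The case of continuous $F$ was stated in [P1], but the underlying estimate is false [DP], and the question was reopened in [P2]. It is also listed as open in [ABOS]. For $\delta=0$ and $\beta\in(\frac12,1)$, Priola [P1] conjectured that uniqueness in law fails for some bounded continuous $F$.

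### New results

**Theorem 1.** *Let $\theta\in[0,1)$, $F\in\mathcal C^\theta$, and*
$$\beta+(1-\theta)\left(\tfrac12+\delta\right)<1. \tag{3}$$
*Then, for every $x\in H$, equation (1) has a strong solution, and pathwise uniqueness and uniqueness in law hold.*

*If (2) holds only on bounded sets, pathwise uniqueness still holds, also for solutions defined up to a stopping time. If in addition $F$ has at most linear growth, a strong solution exists on $[0,T]$.*

**Theorem 2.** *Assume $\sup_ia_{i+1}/a_i<\infty$. Let $\theta\in[0,1)$ and suppose that (3) fails. Then there is a time-independent $F\in\mathcal C^\theta$ for which (1) has two solutions from $x=0$ with different laws.*

The spectral assumption holds whenever the eigenvalues obey a Weyl law.

**Theorem 3.** *Let $\beta+\delta=\frac12$. Uniqueness in law holds for every $x\in H$ if $F$ is continuous on $[0,T]\times H$, or if $F$ is Borel with $\sup|F|\le\frac12$.*

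These theorems have the following consequences.

1. The theorem of [DFPR] holds for every initial condition. For bounded measurable drifts, uniqueness is pathwise in the whole range $\beta+\delta<\frac12$ of [BOS].

2. For $\beta=0$ the exact condition is $\theta>\frac{2\delta-1}{2\delta+1}$. Consider the Dirichlet Laplacian on a bounded domain in $\mathbb R^d$, with $\delta$ slightly above $\frac d4-\frac12$. All bounded measurable drifts are allowed for $d\le3$, and all $\theta>1-\frac4d$ for $d\ge4$. By comparison, [ABGS] needs $\theta>\frac13$ for $d=3$ and does not reach $d\ge8$.

3. On the line $\beta+\delta=\frac12$, Hölder drifts of any size give pathwise uniqueness. An example is $\partial_tu=\partial_\xi^2u+\partial_\xi f(u)+\dot W$ on $(0,1)$, with Dirichlet conditions and any Hölder flux $f$. Continuous drifts give uniqueness in law, while bounded measurable drifts need not.

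4. Priola's conjecture is true: take $\theta=2\beta-1$ in Theorem 2. Every larger Hölder exponent gives pathwise uniqueness.

5. Drifts $B:D(A^\alpha)\to D(A^{-\beta})$, as in [BOS, ABOS], reduce to (1) by considering $A^\alpha X$. If $Z$ is continuous in $D(A^\alpha)$ and $x\in D(A^\alpha)$, the sharp condition becomes $\beta+\theta\alpha+(1-\theta)(\frac12+\delta)<1$.

Sharpness refers to the whole class $\mathcal C^\theta$; drifts with special structure can behave better. We do not decide whether uniqueness in Theorem 3 is pathwise.

### Method

We first prove a dimension-free Lipschitz estimate for the Kolmogorov equation *with* the drift. We use the Ishii–Lions doubling of variables [IL], the analytic counterpart of coupling by reflection [PP], and we reflect separately in each dyadic spectral block. For $\theta>0$, the martingale decomposition behind Lê's stochastic sewing lemma [L] then gives uniqueness without any estimate on second derivatives.

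For $\theta=0$ this decomposition loses a constant at each dyadic time scale. We prove a discrete form of Davie's estimate [D], using time reversal as in [S]. It lets us cross exponentially many scales at linear cost.

Existence follows the scheme of Gyöngy and Krylov [GK]. Theorem 3 adapts the perturbation and localization method of Stroock and Varadhan [SV].

## 2. Preliminaries

We write $\Pi_m$ for the projection onto $\operatorname{span}(e_1,\dots,e_m)$, $\mathbb E_s$ for conditional expectation given $\mathcal F_s$, and $\|\cdot\|$ for the $L^2(\Omega)$ norm. The noise $W$ is regarded as an element of $C([0,T];\mathbb R^{\mathbb N})$.

### Controlled processes

Let $\beta<1$ and fix $L$. A *controlled process* from $x$ is a process
$$Y_t=e^{-tA}x+V^c_t+Z_t,\qquad V^c_t=\int_0^tA^\beta e^{-(t-r)A}c_r\,dr,$$
where $c$ is progressively measurable and $|c|\le L$.

**Lemma 4.** *The laws of controlled processes from $x$ are tight in $C([0,T];H)$. Any joint limit in law of finitely many such processes and their common noise consists of controlled processes driven by the limiting noise.*

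*Proof.* The set of deterministic controls with $|c|\le L$ is weakly compact in $L^2(0,T;H)$. On this set, $c\mapsto\Pi_mV^c$ is continuous from the weak to the uniform topology. Also $|(I-\Pi_m)V_t^c|\le Ca_m^{-\varepsilon}$ for $0<\varepsilon<1-\beta$. Hence the paths $V^c$ form a compact set, which gives tightness.

The same compactness shows that a limit has the required form pathwise. Its control can be chosen progressively measurable by taking left derivatives in the coordinate equations. Independence of the noise increments from the joint past passes to the limit. ∎

Let $R_qg(y)=\mathbb E\,g(e^{-qA}y+Z_q)$ be the Ornstein–Uhlenbeck semigroup and $\mu$ its invariant Gaussian measure. Put
$$Q_q=\tfrac12A^{-1-2\delta}(I-e^{-2qA}),\qquad \Lambda_q=Q_q^{-1/2}e^{-qA}.$$
The eigenvalues of $\Lambda_q^2$ are $2a_i^{1+2\delta}/(e^{2qa_i}-1)$. Therefore
$$|\Lambda_qv|\le q^{-1/2}|A^\delta v|,\qquad \|A^\beta\Lambda_q\|_{\rm op}\le Cq^{-1/2-(\beta+\delta)_+}. \tag{4}$$

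By the Cameron–Martin theorem, the measures $R_q(y,\cdot)$, $y\in H$, are mutually equivalent for $q>0$. By invariance they are equivalent to $\mu$. For bounded Borel $g$, the function $R_qg$ is continuously differentiable [DZ, Theorem 6.2.2], with
$$\langle DR_qg(y),v\rangle=\mathbb E\big[g(e^{-qA}y+Z_q)\langle\Lambda_qv,Q_q^{-1/2}Z_q\rangle\big]. \tag{5}$$

If $g$ is a smooth function of finitely many coordinates, bounded with its derivatives, Itô's formula gives, for every controlled $Y$,
$$\mathbb E_sg(Y_t)=R_{t-s}g(Y_s)+\mathbb E_s\int_s^t\langle A^\beta DR_{t-r}g(Y_r),c_r\rangle\,dr. \tag{6}$$

### Exponents and approximation

Until the end of Section 4, assume (2) and (3). Put $\kappa=(1-\theta)h$. Condition (3) says exactly that we can choose $\gamma$ with
$$\kappa-\tfrac12<\gamma<\tfrac12-\beta.$$
Set
$$|z|_\gamma=|A^\gamma z|,\qquad \eta=\tfrac12-(\beta+\gamma)_+>0,\qquad \omega=\tfrac12\min\{\theta,\ \gamma-\kappa+\tfrac12\}.$$
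Then $\omega>0$ if $\theta>0$. If $\theta=0$, then $\omega=0$ and $\gamma>\delta$. Constants $C$ may depend on $A$, $T$, $L$ and the exponents, but not on $m$.

**Lemma 5.**

(a) *If $\theta=0$ and $Y$ is controlled, then almost surely the conditional law of $Y_t$ given $\mathcal F_s$ is within $C(t-s)^\eta$ of $R_{t-s}(Y_s,\cdot)$ in total variation.*

(b) *There are maps $F^m(t,y)=\Pi_mF^m(t,\Pi_my)$, smooth with bounded derivatives and satisfying (2), such that for every $x$*
$$\varepsilon_m:=\sup_Y\ \mathbb E\int_0^T|F^m-F|(t,Y_t)\,dt\longrightarrow0.$$
*The supremum is over all controlled processes from $x$.*

*Proof.* (a) By (4) and (5),
$$|A^\beta DR_qg(y)|\le Cq^{\eta-1}\big(R_q(g^2)(y)\big)^{1/2},\qquad 0<q\le T. \tag{7}$$
This is integrable in $q$. By (5), both sides of (6) are therefore stable under bounded pointwise convergence of $g$. So (6) extends to all bounded Borel $g$. Apply it to indicators of sets in a countable generating algebra.

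(b) Extend $F$ by zero for $t\notin[0,T]$.

Suppose $\theta>0$. Mollify $\Pi_mF$ on $\mathbb R\times\Pi_mH$ at scale $1/m$. This preserves (2). Lebesgue differentiation on a countable dense subset of $H$, together with (2), shows that for almost every $t$ we have $F^m(t,\cdot)\to F(t,\cdot)$ uniformly on compact sets. The claim follows from tightness.

Suppose $\theta=0$. The maps
$$(t,y)\mapsto\int\Pi_mF\big(t,\Pi_my+(I-\Pi_m)y'\big)\,\mu(dy')$$
satisfy (2). They converge to $F$ in $L^2(dt\otimes\mu)$ by martingale convergence. Mollify them at sufficiently small scales, so that $g_m=|F^m-F|\to0$ in $L^2(dt\otimes\mu)$. It suffices to argue along subsequences on which $g_m\to0$ almost everywhere.

Fix $t>0$ such that $g_m(t,\cdot)\to0$ $\mu$-almost everywhere. For any controlled processes $Y^m$ from $x$, (6) and (7) give
$$\mathbb E\,g_m(t,Y^m_t)\le R_t[g_m(t,\cdot)](x)+C\int_0^t(t-r)^{\eta-1}\,\mathbb E\big(R_{t-r}[g_m(t,\cdot)^2](Y^m_r)\big)^{1/2}dr.$$
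For fixed $q>0$, the functions $R_q[g_m(t,\cdot)^2]$ tend to zero pointwise and are equi-Lipschitz by (5). They therefore tend to zero uniformly on compact sets. Tightness and dominated convergence show that the right side tends to zero. Now integrate in $t$. ∎

## 3. A dimension-free Lipschitz estimate

Let $X^{m;s,x}$ solve (1) with drift $F^m$, starting from $x$ at time $s$. Put
$$u^m_{s,t}(x)=\mathbb E\int_s^tF^m(r,X^{m;s,x}_r)\,dr.$$
This function depends only on $\Pi_mx$ and is bounded by $L(t-s)$. As a function of $(s,x)$, it is the classical solution on $\Pi_mH$ of
$$\partial_su+\mathcal L_su+F^m=0,\quad u|_{s=t}=0,\qquad \mathcal L_s=\tfrac12\operatorname{Tr}(A^{-2\delta}D^2)+\langle-Ax+A^\beta F^m(s,x),D\rangle.$$

**Proposition 6.** *There is $\tau_0\in(0,1]$, independent of $m$, such that for $0<t-s\le\tau_0$,*
$$|u^m_{s,t}(x)-u^m_{s,t}(y)|\le C(t-s)^{1/2+\omega}|x-y|_\gamma. \tag{8}$$
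*Moreover, every solution $X$ of (1) satisfies*
$$\mathbb E_s\int_s^tF(r,X_r)\,dr=\lim_{m\to\infty}u^m_{s,t}(X_s)\quad\text{in }L^2(\Omega;H). \tag{9}$$

*Proof.* **Step 1: weights.** Let $\tau=t-s$ and $\lambda_j=2^ja_1$ for $j\ge0$. Let $z_j$ denote the component of $z$ in the spectral subspace of $A$ for $[\lambda_j,2\lambda_j)$. On that subspace $A^{-2\delta}\ge\sigma_j^2$, where $\sigma_j=2^{-|\delta|}\lambda_j^{-\delta}$. Define
$$\bar\lambda_j=\max(\lambda_j,\tau^{-1}),\qquad \ell_j=\sigma_j\bar\lambda_j^{-1/2},\qquad w_j=\frac{\ell_j^{\theta-1}}{\bar\lambda_j}=\sigma_j^{\theta-1}\bar\lambda_j^{-(1+\theta)/2}.$$
Then
$$\bar\lambda_jw_j\ell_j=\sigma_j^2w_j/\ell_j=\ell_j^\theta. \tag{10}$$

We have $\lambda_j^\beta w_j\le C\lambda_j^{\beta+\kappa-1}$, which is summable by (3). Each $w_j$ tends to zero as $\tau\to0$. We can therefore choose $\tau_0$ so that, for $\tau\le\tau_0$,
$$2^{|\beta|}L\sum_j\lambda_j^\beta w_j\le\tfrac14. \tag{11}$$

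**Step 2: doubling variables.** Fix a unit vector $v\in H$. Put $U(r,x)=\langle u^m_{r,t}(x),v\rangle/L$ and $f=\langle F^m,v\rangle/L$. Let
$$\phi(\rho)=\rho+1-e^{-\rho},\qquad \Phi(z)=\sum_jw_j\ell_j\,\phi(|z_j|/\ell_j),\qquad k(r)=4e^{(t-r)/\tau}.$$
Note that $\phi(0)=0$, $1\le\phi'\le2$ and $\phi''=-e^{-\rho}$. We claim that, for all small $\varepsilon>0$,
$$\Psi(r,x,y):=U(r,x)-U(r,y)-k(r)\Phi(x-y)-\varepsilon(|x|^2+|y|^2)\le0$$
on $[s,t]\times\Pi_mH\times\Pi_mH$.

Otherwise $\Psi$ has a positive maximum at a point with $r<t$ and $z=x-y\ne0$. Let $S=\{j:z_j\neq0\}$. For $j\in S$, put $\rho_j=|z_j|/\ell_j$ and $n_j=z_j/|z_j|$. Write $k=k(r)$ and suppress $r$. Below, $C_m$ may depend on $m$ but not on $\varepsilon$.

*First-order terms.* Translating $x$ and $y$ together shows that
$$p:=DU(x)-2\varepsilon x=DU(y)+2\varepsilon y.$$
Varying $x$ within one block gives $|p_j|\le2kw_j$ for every $j$, and $p_j=kw_j\phi'(\rho_j)n_j$ for $j\in S$. Hence, by (11),
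$$\langle Az,p\rangle\ge k\sum_{j\in S}\lambda_jw_j|z_j|,\qquad \langle F^m(x)-F^m(y),A^\beta p\rangle\le\tfrac k2|z|^\theta.$$
The remaining first-order terms of $\mathcal LU(x)-\mathcal LU(y)$ are
$$2\varepsilon\langle-Ax+A^\beta F^m(x),x\rangle+2\varepsilon\langle-Ay+A^\beta F^m(y),y\rangle\le C_m\varepsilon.$$

*Second-order terms.* Put $G=D^2U(x)-D^2U(y)$. Translating $x$ and $y$ together gives $G\le4\varepsilon I$. For $j\in S$, the function $\Psi$ is twice differentiable in the direction $(n_j,-n_j)$, so
$$\langle Gn_j,n_j\rangle\le-4k(w_j/\ell_j)e^{-\rho_j}+4\varepsilon.$$
The vectors $n_j$ lie in distinct blocks, so $A^{-2\delta}-\sum_{j\in S}\sigma_j^2\,n_j\otimes n_j\ge0$. By (10),
$$\tfrac12\operatorname{Tr}(A^{-2\delta}G)\le-2k\sum_{j\in S}\ell_j^\theta e^{-\rho_j}+C_m\varepsilon.$$

*The contradiction.* At the maximum, $\partial_r\Psi\le0$. The equation for $U$ then gives
$$\frac k\tau\Phi(z)\le\mathcal LU(x)-\mathcal LU(y)+f(x)-f(y).$$
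Insert the preceding bounds, and use (10) and $\Phi(z)\ge\sum_jw_j|z_j|$. We obtain
$$k\sum_{j\in S}\ell_j^\theta(\rho_j+2e^{-\rho_j})\le\big(1+\tfrac k2\big)|z|^\theta+C_m\varepsilon.$$
Call the sum on the left $\Sigma$. Since $\rho+2e^{-\rho}\ge\max(1,\rho)\ge\rho^\theta$, we have
$$\Sigma\ge\sum_{j\in S}|z_j|^\theta\ge|z|^\theta.$$
As $k\ge4$, it follows that $\Sigma\le C_m\varepsilon$. But $\Sigma$ is at least the minimum of $\ell_j^\theta$ over the finitely many blocks of $\Pi_mH$. This is a contradiction for small $\varepsilon$.

Letting $\varepsilon\to0$ and taking the supremum over $v$, we conclude that
$$|u^m_{s,t}(x)-u^m_{s,t}(y)|\le8eL\sum_jw_j|x_j-y_j|. \tag{12}$$

**Step 3: conclusion.** Since $0\le\omega\le\theta/2$, we have $w_j\le C\tau^{1/2+\omega}\lambda_j^{\kappa-1/2+\omega}$. As $\kappa-\frac12+\omega<\gamma$, the Cauchy–Schwarz inequality turns (12) into (8).

By (11) and (12), the operators $Du^m_{r,t}(x)A^\beta$ are bounded uniformly in $m$, $x$ and $r\in[s,t]$. Itô's formula gives
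$$u^m_{s,t}(X_s)=\mathbb E_s\int_s^t\Big[F^m(r,X_r)-Du^m_{r,t}(X_r)A^\beta\Pi_m(F-F^m)(r,X_r)\Big]dr.$$
Lemma 5(b) now gives (9) in $L^1$. Uniform boundedness gives it in $L^2$. ∎

## 4. Proof of Theorem 1

Let $X,Y$ be solutions with the same noise, starting from $x,y$ with $|x-y|_\gamma<\infty$. Put
$$D_t=X_t-Y_t,\qquad I_{s,t}=\int_s^t\big(F(r,X_r)-F(r,Y_r)\big)dr,\qquad \bar I_{s,t}=\mathbb E_sI_{s,t}.$$
Write $\|D\|_\gamma=\|A^\gamma D\|$. On a window $[t_0,t_0+\Delta]\cap[0,T]$ with $\Delta\le\tau_0$, define
$$N=\sup_t\|D_t\|_\gamma,\qquad \mathcal E=\sup_{s<t}\frac{\|I_{s,t}\|}{(t-s)^{1/2}}\le2L.$$

Integration by parts in the mild equation gives
$$D_t-e^{-(t-s)A}D_s=A^\beta e^{-(t-s)A}I_{s,t}+\int_s^tA^{1+\beta}e^{-(t-r)A}I_{r,t}\,dr.$$
We have $\|A^{\beta+\gamma}e^{-qA}\|_{\rm op}\le Cq^{\eta-1/2}$ and $\|A^{1+\beta+\gamma}e^{-qA}\|_{\rm op}\le Cq^{\eta-3/2}$. Hence
$$\|D_t-e^{-(t-s)A}D_s\|_\gamma\le C\mathcal E(t-s)^\eta,\qquad N\le\|D_{t_0}\|_\gamma+C\mathcal E\Delta^\eta. \tag{13}$$
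In particular, $N$ is finite on every window. By Proposition 6,
$$\|\bar I_{s,t}\|\le C(t-s)^{1/2+\omega}N. \tag{14}$$

Fix $[s,t]$ in the window. Let $\mathcal P_n$ be its partition into $2^n$ equal intervals, and put $\Gamma_n=\sum_{J\in\mathcal P_n}\bar I_J$. For $n'>n$ and $J\in\mathcal P_n$, put
$$\Gamma_{n'}(J)=\sum_{J'\in\mathcal P_{n'},\,J'\subset J}\bar I_{J'}.$$
Both $\Gamma_{n'}(J)$ and $I_J$ are measurable at the right endpoint of $J$. Both have conditional mean $\bar I_J$ at its left endpoint. Orthogonality of martingale differences gives
$$\|\Gamma_{n'}-\Gamma_n\|^2\le\sum_{J\in\mathcal P_n}\|\Gamma_{n'}(J)\|^2,\qquad \|I_{s,t}-\Gamma_n\|\le2L(t-s)2^{-n/2}. \tag{15}$$

### 4.1 Uniqueness for $\theta>0$

By (14) and (15),
$$\|\Gamma_{n+1}-\Gamma_n\|\le C(t-s)^{1/2}2^{-n\omega}N.$$
Since $\omega>0$, summation gives $\mathcal E\le CN$. For small $\Delta$, (13) then gives $N\le2\|D_{t_0}\|_\gamma$. Iterating over windows yields
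$$\sup_{t\le T}\|X_t-Y_t\|_\gamma\le C|x-y|_\gamma.$$
This proves pathwise uniqueness.

### 4.2 Uniqueness for $\theta=0$

**Lemma 7.** *Let $\varphi_1,\dots,\varphi_M:\Pi_mH\to H$ be $C^1$ maps with $|\varphi_k|\le\tau$ and $|D\varphi_k(z)v|\le\tau^{1/2}|v|_\gamma$ for all $z,v$. Put $\hat Z_k=\Pi_mZ_{k\tau}$. For $v\in\Pi_mH$ and $v_k=e^{-k\tau A}v$,*
$$\Big\|\sum_{k=1}^M\big(\varphi_k(\hat Z_k+v_k)-\varphi_k(\hat Z_k)\big)\Big\|\le C(M\tau)^{1/2}|v|_\gamma.$$

*Proof.* The hypotheses are invariant under translation of each $\varphi_k$. It therefore suffices to prove the same bound for $\sum_kD\varphi_k(\hat Z_k)v_k$.

The innovations $G_k=\hat Z_k-e^{-\tau A}\hat Z_{k-1}$ are independent centred Gaussians with covariance $Q_\tau$ on $\Pi_mH$. Put
$$S_k=\langle Q_\tau^{-1}v_k,G_k\rangle,\qquad \bar S_k=\mathbb E[S_k\mid\hat Z_l,\ l\ge k]=\langle Q_{k\tau}^{-1}v_k,\hat Z_k\rangle.$$
By (4) and $\gamma>\delta$,
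$$\|S_k\|\le C\tau^{-1/2}|v|_\gamma,\qquad \|\bar S_k\|=|\Lambda_{k\tau}v|\le C(k\tau)^{-1/2}|v|_\gamma.$$
Abbreviate $\varphi_k=\varphi_k(\hat Z_k)$, and write
$$D\varphi_k\,v_k=\underbrace{D\varphi_k\,v_k-\varphi_k(S_k-S_{k+1})}_{=:T_k}\ +\ \varphi_k(S_k-\bar S_k)\ -\ \varphi_kS_{k+1}\ +\ \varphi_k\bar S_k.$$
Each of the first three terms has norm at most $C\tau^{1/2}|v|_\gamma$.

The logarithmic derivative of the joint density of $(\hat Z_1,\dots,\hat Z_{M+1})$, in the $k$th variable and the direction $v_k$, is $S_{k+1}-S_k$. Integration by parts therefore gives $\mathbb E[T_k\mid\hat Z_l,\ l\ne k]=0$. Since $T_l$ depends only on $\hat Z_{l-1},\hat Z_l,\hat Z_{l+1}$, the variables $T_k$ and $T_l$ are orthogonal when $|k-l|\ge2$.

The second terms are backward martingale differences, and the third terms are forward martingale differences. So each of the first three sums has norm at most $C(M\tau)^{1/2}|v|_\gamma$. The fourth sum has norm at most $C\sum_{k\le M}\tau(k\tau)^{-1/2}|v|_\gamma$, which satisfies the same bound. ∎

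We now transfer this estimate to the solutions.

**Lemma 8.** *Let $s_k=s_0+k\tau$, $0\le k\le M$, lie in the window. Then*
$$\Big\|\sum_{k=0}^{M-1}\bar I_{s_k,s_{k+1}}\Big\|\le C(M\tau)^{1/2}\Big[(1+M\tau^{\eta/2})N+M^{1/2}(M\tau)^\eta\mathcal E\Big].$$

*Proof.* Put $u_k=u^m_{s_k,s_{k+1}}$. By (9), it suffices to bound $\sum_k(u_k(X_{s_k})-u_k(Y_{s_k}))$ uniformly in $m$.

Let $v=D_{s_0}$. By (8) and (13), replacing each $X_{s_k}$ by $Y_{s_k}+e^{-k\tau A}v$ changes the sum by at most $CM\tau^{1/2}(M\tau)^\eta\mathcal E$ in $L^2$. What remains is
$$\Xi=\sum_{k=0}^{M-1}\big(u_k(Y_{s_k}+e^{-k\tau A}v)-u_k(Y_{s_k})\big).$$
By (8), $|\Xi|\le CM\tau^{1/2}|v|_\gamma$, whatever the values of the $Y_{s_k}$.

Condition on $\mathcal F_{s_0}$, which fixes $v$ and $Y_{s_0}$. Apply Lemma 5(a) at each step. It shows that the conditional law of $(Y_{s_k})_k$ is within $CM\tau^\eta$, in total variation, of the law of the Ornstein–Uhlenbeck chain started at $Y_{s_0}$.

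For that chain, Lemma 7 applies to a constant multiple of the maps $u_k(e^{-k\tau A}Y_{s_0}+\cdot)$, $k\ge1$. The term $k=0$ is bounded directly by (8). Therefore
$$\mathbb E_{s_0}|\Xi|^2\le C\big(M\tau+M\tau^\eta\cdot M^2\tau\big)|v|_\gamma^2.$$
Taking expectations proves the lemma. ∎

Define $n_0=0$ and $n_{i+1}=n_i+1+\lfloor\eta n_i/2\rfloor$. Then $n_i\ge(1+\eta/2)^{i-1}$ for $i\ge1$.

Apply Lemma 8 to each interval of $\mathcal P_{n_i}$, with
$$M=2^{n_{i+1}-n_i}\le2^{1+\eta n_i/2},\qquad M\tau=(t-s)2^{-n_i}.$$
Here $M\tau^{\eta/2}\le2$ and $M^{1/2}(M\tau)^\eta\le2\Delta^\eta2^{-3\eta n_i/4}$. By (15),
$$\|\Gamma_{n_{i+1}}-\Gamma_{n_i}\|\le C(t-s)^{1/2}\big(N+\Delta^\eta2^{-3\eta n_i/4}\mathcal E\big).$$
Sum over $i<k$. Use (14) for $\Gamma_0$, (15) for $I_{s,t}-\Gamma_{n_k}$, and (13) for $N$. For every $k\ge1$ we obtain
$$\mathcal E\le C\big(k\|D_{t_0}\|_\gamma+k\Delta^\eta\mathcal E+2^{-n_k/2}\big).$$

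Choose $\Delta=ck^{-1/\eta}$, with $c>0$ small and independent of $k$. The middle term can then be absorbed, and (13) gives
$$N\le2\|D_{t_0}\|_\gamma+2^{-n_k/2}.$$
At most $Ck^{1/\eta}$ windows cover $[0,T]$. Hence
$$\sup_{t\le T}\|X_t-Y_t\|_\gamma\le2^{Ck^{1/\eta}}\big(|x-y|_\gamma+2^{-n_k/2}\big).$$
Since $n_k$ grows exponentially, for $x=y$ the right side tends to zero as $k\to\infty$. This proves pathwise uniqueness.

### 4.3 Existence and localization

Call a sequence of controlled processes $X^n$ from $x$, with controls $c^n$, *approximate solutions* if
$$\mathbb E\int_0^T|c^n_t-F(t,X^n_t)|\,dt\to0.$$

**Lemma 9.** *For approximate solutions $X^n$, every limit in law of $(X^n,W)$ solves (1). If $X^n$ and $Y^n$ are approximate solutions with the same noise, then $\sup_t|X^n_t-Y^n_t|\to0$ in probability.*

*Proof.* Fix $i$ and $t$, and define the defect
$$d_F(X,W)=\langle X_t-x,e_i\rangle+\int_0^t\langle a_iX_r-a_i^\beta F(r,X_r),e_i\rangle\,dr-a_i^{-\delta}W^i_t.$$
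The functional $d_{F^m}$ is continuous, and it is uniformly bounded on controlled processes. A limit $(X,W)$ is controlled by Lemma 4. Using Lemma 5(b) twice,
$$\mathbb E|d_F(X,W)|\le C_i\varepsilon_m+\lim_n\mathbb E|d_{F^m}(X^n,W)|\le2C_i\varepsilon_m.$$
Letting $m\to\infty$ proves the first assertion.

For the second, the triples $(X^n,Y^n,W)$ are tight. Every limit is a pair of solutions with the same noise and initial value. These coincide by pathwise uniqueness. ∎

Let $X^m$ be the strong solution with the Lipschitz drift $F^m$. These are approximate solutions by Lemma 5(b). Applying Lemma 9 to pairs of subsequences shows that $(X^m)$ is Cauchy in probability. Its limit is a strong solution. Every solution equals this limit constructed from its own noise, so its law is unique.

Now suppose that (2) holds only on bounded sets. Let $\pi_R$ be the nearest-point projection onto the closed ball of radius $R>|x|$. Then $F_R(t,y)=F(t,\pi_Ry)$ belongs to $\mathcal C^\theta$.

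Let $X,Y$ solve (1) from $x$ up to a stopping time $\rho$, decreased so that both remain in this ball. After $\rho$, continue both with the smooth drift $(F_R)^n$ and the same noise. By Lemma 5(b), this produces two sequences of approximate solutions for $F_R$. Lemma 9 shows that $X=Y$ on $[0,\rho]$. Now let $R\to\infty$.

Finally, suppose $F$ has linear growth. The kernel $(t-r)^{-\beta_+}$ is integrable, so the singular Gronwall inequality bounds the solutions for $F_R$ by $C(1+|x|+\sup_t|Z_t|)$, uniformly in $R$. They therefore patch together to a strong solution on $[0,T]$. This completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

We transmit a sign from infinitely high frequencies down to a fixed mode. Each mode in the construction averages many almost independent readings of the next one, which prevents errors from accumulating.

It suffices to treat $\beta=1-(1-\theta)h$, which is less than $1$. For a larger exponent $\beta'$, replace $F$ by $A^{\beta-\beta'}F$.

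**The drift.** Let $M\ge2$ be a large absolute constant, chosen below. By the spectral assumption, we can choose eigenvalues
$$\mu_1<\nu_1<\mu_2<\nu_2<\cdots$$
with consecutive ratios in $[M,CM]$ and $\mu_1\ge\max(1,11/T)$. Let $f_k$ and $f_k'$ be basis eigenvectors for $\mu_k$ and $\nu_k$. Put
$$\xi_k(x)=\mu_k^h\langle x,f_k\rangle,\qquad \zeta_k(x)=\nu_k^h\langle x,f'_k\rangle,\qquad \psi(r)=\max(-1,\min(r,1)).$$
Define
$$F(x)=128\sum_{k\ge1}\mu_k^{-\theta h}\,\chi_k(x)\,\psi(\xi_{k+1}(x))\,f_k,$$
where
$$\chi_k=1\quad\text{if }\theta>0,\qquad \chi_k=\mathbf 1\{\zeta_1,\dots,\zeta_k>0,\ \zeta_{k+1}\le0\}\quad\text{if }\theta=0.$$

If $\theta=0$, at most one $\chi_k(x)$ is nonzero, so $F\in\mathcal C^0$. If $0<\theta<1$, then $F$ is bounded and
$$|F(x)-F(y)|\le C\sum_k\mu_k^{-\theta h}\min(1,\mu_k^h|x-y|)\le C|x-y|^\theta.$$
The last step follows by splitting the geometric sum at $\mu_k^h|x-y|=1$.

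**Truncation.** Modify $F$ by deleting the terms $k>n$ and replacing $\chi_n\psi(\xi_{n+1})$ by $1$. The resulting system is triangular, so it has an explicit solution $X^n$ from $0$.

Write $\xi_k(t)$, $\zeta_k(t)$, $\chi_k(t)$ for the values at $X_t^n$. Since $h+\beta-\theta h=1$, for $k<n$ we have
$$\xi_k(t)=O_k(t)+128\int_0^t\mu_ke^{-\mu_k(t-s)}\chi_k(s)\psi(\xi_{k+1}(s))\,ds. \tag{16}$$
The processes $O_k$ and $\zeta_k$ are independent Ornstein–Uhlenbeck processes started at zero. Their rates are $\mu_k$ and $\nu_k$, and their stationary variance is $\frac12$.

Put $t_k=5\sum_{j\ge k}\mu_j^{-1}\le10/\mu_k$. If $\theta>0$, let $U_k(t)=\Omega$. If $\theta=0$, let $U_k(t)$ be the event that $\zeta_1,\dots,\zeta_{k-1}$ are positive throughout $[t-t_k,t]$.

**Claim.** *For $k\le n$ and $t_k+\mu_k^{-1}\le t\le T$, there is an event $G_k(t)$, determined by $(O_j,\zeta_j)_{j\ge k}$ on $[t-t_k,t]$, such that*
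$$\mathbb P(G_k(t))\ge\tfrac{31}{32},\qquad \xi_k(t)\ge1\ \text{ on }U_k(t)\cap G_k(t).$$

*Proof.* By Chebyshev's inequality, $\mathbb P(O_k(t)<-6)\le\frac1{72}$. For $k=n$ we have $\xi_n(t)=O_n(t)+128(1-e^{-\mu_nt})$, so $G_n(t)=\{O_n(t)\ge-6\}$ works.

Assume the claim for $k+1$. For $s\in[t-5/\mu_k,t]$ we have
$$[s-t_{k+1},s]\subset[t-t_k,t]\subset[\mu_k^{-1},T].$$
Let $B(s)$ be the event that $\zeta_k$ has a zero in $[s-t_{k+1},s]$. In time units of $1/\nu_k$, this interval has length at most $10/M$ and starts after time $1$. At its start, $\zeta_k$ is therefore Gaussian with variance bounded below. The oscillation of $\zeta_k$ over the interval tends to zero in probability as $M\to\infty$, uniformly in $k$ and $s$. Thus $\mathbb P(B(s))\le\frac1{32}$ for large $M$.

Set
$$\Theta(s)=\mathbf 1\{\zeta_k(s)>0\ge\zeta_{k+1}(s)\}-2\cdot\mathbf 1_{B(s)\cup G_{k+1}(s)^c}.$$
Then $\mathbb E\Theta(s)\ge\frac14-\frac18=\frac18$. On $U_k(t)$ we have
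$$\chi_k(s)\psi(\xi_{k+1}(s))\ge\Theta(s). \tag{17}$$
Indeed, on $B(s)\cup G_{k+1}(s)^c$ the right side is at most $-1$. Outside this event there are three cases.

- If $\theta>0$, the left side equals $1$ by the induction hypothesis.
- If $\theta=0$ and $\zeta_k(s)\le0$, both sides vanish.
- If $\theta=0$ and $\zeta_k(s)>0$, then $U_{k+1}(s)$ holds. Hence $\psi(\xi_{k+1}(s))=1$, and the two sides agree.

The variable $\Theta(s)$ depends only on independent Ornstein–Uhlenbeck processes of rate at least $\nu_k$, observed on $[s-t_{k+1},s]$. Two values of such a process at time distance $q$ have correlation at most $e^{-\nu_kq}$. The Markov property and the Gaussian maximal correlation inequality, which follows from the Hermite expansion, give
$$|\operatorname{Cov}(\Theta(s),\Theta(s'))|\le4\exp\big(-\nu_k(|s-s'|-t_{k+1})_+\big).$$
Consequently $\bar\Theta=\int_{t-5/\mu_k}^t\mu_ke^{-\mu_k(t-s)}\Theta(s)\,ds$ satisfies
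$$\mathbb E\bar\Theta\ge\frac{1-e^{-5}}8>\frac1{10},\qquad \operatorname{Var}\bar\Theta\le8\mu_k(t_{k+1}+\nu_k^{-1})\le\frac{48}M.$$
For large $M$, this gives $\mathbb P(\bar\Theta<\frac1{16})\le\frac1{64}$.

Take $G_k(t)=\{\bar\Theta\ge\frac1{16},\ O_k(t)\ge-6\}$. It has the required probability and dependence. On $U_k(t)\cap G_k(t)$, (16) and (17) give
$$\xi_k(t)\ge-6-128e^{-5}+8\ge1.$$
This proves the claim. ∎

**Two solutions.** Since $U_1(T)=\Omega$, we have $\mathbb P(\xi_1(X^n_T)\ge1)\ge\frac{31}{32}$ for every $n$. The truncated drifts are uniformly bounded. By Lemma 4, a subsequence of $(X^n,W)$ converges in law to some $(X,W)$.

Each coordinate of $F$ is continuous away from finitely many hyperplanes $\{\zeta_j=0\}$. The processes $\zeta_j(X)$ are Ornstein–Uhlenbeck processes, so $X$ spends zero time on these hyperplanes. We can therefore pass to the limit in each coordinate equation. Thus $X$ solves (1), and
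$$\mathbb P(\xi_1(X_T)\ge1)\ge\tfrac{31}{32}.$$

Let $\mathcal J$ be the isometry that reverses every $f_k$ and fixes all other basis vectors. It commutes with $A$, and $F(\mathcal Jx)=\mathcal JF(x)$. Hence $\mathcal JX$ solves (1) from $0$, with noise $\mathcal JW$. But $\mathbb P(\xi_1(\mathcal JX_T)\ge1)\le\frac1{32}$. The two laws differ. ∎

## 6. Proof of Theorem 3

Let $\beta+\delta=\frac12$. Then $\beta<1$, so Lemma 4 and formula (6) apply.

**Step 1: an $L^2$ estimate.** Fix $x$. Put $\nu_t=R_t(x,\cdot)$ and $\nu(dt,dy)=dt\,\nu_t(dy)$, and write $\|\cdot\|_\nu$ for the norm of $L^2(\nu)$. Estimates of the following type are classical for the invariant measure [CG]. Using $\nu$ instead lets us start from a prescribed point.

A *test function* is a smooth function $g_t(y)$ of time and finitely many coordinates, bounded with its derivatives. For such $g$, put
$$Kg(s,y)=\int_s^TA^\beta DR_{t-s}g_t(y)\,dt.$$
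We claim that
$$\|Kg\|_\nu\le\sqrt2\,\|g\|_\nu. \tag{18}$$

With $q=t-s$, we have
$$a_i^\beta\partial_iR_qg_t=a_i^{1/2}e^{-qa_i/2}\,R_{q/2}\big(a_i^{-\delta}\partial_iR_{q/2}g_t\big).$$
Apply Cauchy–Schwarz in $t$, using $\int_0^\infty a_ie^{-qa_i}dq=1$. Then apply Jensen's inequality and sum over $i$:
$$|Kg(s,y)|^2\le\int_s^TR_{q/2}\big(|A^{-\delta}DR_{q/2}g_t|^2\big)(y)\,dt.$$
Integrate against $\nu$. Using $\nu_sR_{q/2}=\nu_r$ for $r=(s+t)/2$, we get
$$\|Kg\|_\nu^2\le2\int_0^T\!\!\int_{t/2}^t\nu_r\big(|A^{-\delta}DR_{t-r}g_t|^2\big)\,dr\,dt.$$
Itô's isometry for the martingale $r\mapsto R_{t-r}g_t(e^{-rA}x+Z_r)$ bounds the inner integral by $\nu_t(g_t^2)$. This proves (18).

**Step 2: small drifts.** Let $Y$ be a controlled process from $x$ with $|c|\le\frac12$. Define its occupation measure by $m_Y(g)=\mathbb E\int_0^Tg_t(Y_t)\,dt$. By (6), for test functions,
$$m_Y(g)=\nu(g)+\mathbb E\int_0^T\langle Kg(s,Y_s),c_s\rangle\,ds. \tag{19}$$
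If $m_Y$ has a density $p_Y\in L^2(\nu)$, then (18) and (19) give $\|p_Y\|_\nu\le\sqrt T+2^{-1/2}\|p_Y\|_\nu$. Hence $\|p_Y\|_\nu\le4\sqrt T$.

For the process $Y^n$ with control $\Pi_nc$, such a density exists by Girsanov's theorem, because $A^{\beta+\delta}\Pi_nc$ is bounded. Since $Y^n\to Y$, we obtain $|m_Y(g)|\le4\sqrt T\|g\|_\nu$ for all test functions. Thus $m_Y$ always has a density in $L^2(\nu)$.

Now let $X,Y$ be solutions from $x$, with $\sup|F|\le\frac12$. By (19),
$$(m_X-m_Y)(g)=(m_X-m_Y)\big(\langle Kg,F\rangle\big).$$
So $\|p_X-p_Y\|_\nu\le2^{-1/2}\|p_X-p_Y\|_\nu$, and $p_X=p_Y$. By continuity of paths, $X_t$ and $Y_t$ have the same law for every $t$.

This argument applies to every initial time and point. The noise is a functional of the solution, and regular conditional laws of a solution after a stopping time are again solution laws. Successive conditioning therefore determines all finite-dimensional distributions, as in [SV, Chapter 6]. This proves uniqueness in law when $\sup|F|\le\frac12$.

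**Step 3: continuous drifts.** Fix an initial pair $(s,x)$. Put $c_0=F(s,x)$ and
$$\tilde F=c_0+\pi_{1/2}(F-c_0).$$
Subtracting the deterministic path $\int_s^tA^\beta e^{-(t-r)A}c_0\,dr$ reduces the equation with drift $\tilde F$ to Step 2. So that equation has uniqueness in law.

Let $X$ solve the equation with drift $F$ from $(s,x)$, and let
$$\rho=\inf\{t\ge s:|F(t,X_t)-c_0|\ge\tfrac12\}\wedge T.$$
Let $X^n$ equal $X$ up to $\rho$, and continue it afterwards with the delayed control $\tilde F(t,X^n_{(t-1/n)\vee s})$. By Lemma 4, the tuples $(X,\rho,X^n,W)$ have a subsequential limit in law $(X,\rho,\tilde X,W)$.

Since $\tilde F$ is bounded and continuous, $\tilde X$ solves the equation with drift $\tilde F$. It agrees with $X$ up to $\rho$, and $\rho$ is the same hitting time for both paths. Hence the law of $(\rho,X_{\cdot\wedge\rho})$ is determined by $(s,x)$.

Condition at $\rho$ and repeat the argument from $(\rho,X_\rho)$. Since $t\mapsto F(t,X_t)$ is uniformly continuous, the successive stopping times almost surely reach $T$ after finitely many steps. The law of $X$ is therefore unique. ∎
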